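# Reflection groups, convex geometry of a Coxeter eigenvector and noncrossing partitions

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $W$ be an irreducible well-generated complex reflection group, $c$ a Coxeter element, and $v_0$ an eigenvector of $c$ for $e^{2i\pi/h}$. We prove that a parabolic subgroup $P$ is noncrossing if and only if $Pv_0$ is the vertex set of a face of the convex hull of $Wv_0$, and we determine the facets of this polytope. The argument never distinguishes between types. It gives a case-free proof that $\mathrm{NCP}_W$ is a lattice, which was available only for real groups, and shows that meets are intersections of parabolic subgroups. It also gives a case-free proof that the reflection arrangement of $W$ is $K(\pi,1)$.

**Keywords:** complex reflection groups, noncrossing partitions, lattice property, orbit polytope, Hurwitz action, dual braid monoid.

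## Introduction

### Noncrossing partitions of type $W$

Let $V$ be a Hermitian space of dimension $n\ge2$, and $W\subseteq \mathrm U(V)$ a finite irreducible reflection group generated by $n$ reflections. Let $h$ be its largest invariant degree. A *Coxeter element* is an element $c$ having an eigenvector $v_0\in V^{\rm reg}$ for the eigenvalue $\zeta=e^{2i\pi/h}$. Here $V^{\rm reg}$ is the complement of the reflecting hyperplanes.

Denote by $\ell$ the length with respect to all reflections. A product $uw$ is *reduced* if $\ell(uw)=\ell(u)+\ell(w)$, and we then write $u\preccurlyeq uw$. The poset of noncrossing partitions is
$$\mathrm{NCP}_W=\{w\in W\mid w\preccurlyeq c\}.$$
For $w\in\mathrm{NCP}_W$, let $W_w$ be the pointwise stabiliser of $\ker(w-1)$. These groups are the *noncrossing parabolic subgroups*.

### Two questions

The introduction of Ripoll's thesis [Ri] records two problems about this poset.

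The first is to explain why it is a lattice. The Garside structure of the dual braid monoid depends on this property, and so does Bessis's proof of the $K(\pi,1)$ conjecture [Be2]. For real groups there are uniform proofs [BW2, IT, Re1], all based on Coxeter theory. For the other groups, the only proof we know goes through the Shephard–Todd classification, using [BC] and computer checks [Be2, §8].

The second is to give a geometric meaning to the word "noncrossing". Planar models exist for the infinite series and for some exceptional real groups [BC, Re2].

### Main results

One construction answers both questions. Let $K$ be the convex hull of the orbit $Wv_0$ in $V\simeq\mathbb R^{2n}$. A *flat* is an intersection of reflecting hyperplanes.

**Theorem A.**

1. *A parabolic subgroup $P$ is noncrossing if and only if $Pv_0$ is the vertex set of a face of $K$.*
2. *The orthogonal projection of $K$ onto each one-dimensional flat is a regular $h$-gon. The facets of $K$ are the preimages in $K$ of the edges of these polygons.*

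Thus $K$ does for noncrossing parabolic subgroups what the permutahedron does for the standard parabolic subgroups of a Coxeter group. To our knowledge Theorem A is new even for real groups.

**Theorem B.** *The poset $\mathrm{NCP}_W$ is a lattice, and $W_{u\wedge w}=W_u\cap W_w$ for all $u,w\in \mathrm{NCP}_W$.*

Let $\mathbf B$ be the group with generators $[w]$, for $w\in\mathrm{NCP}_W$, and relations $[u][w]=[uw]$ whenever $uw\preccurlyeq c$ is reduced.

**Theorem C.** *The space $W\backslash V^{\rm reg}$ is aspherical, and its fundamental group $B(W)$ is the Garside group $\mathbf B$.*

The lattice property and Theorem C are due to Bessis [Be2]; what is new is that our proofs are case-free. Besides general invariant theory, they use only the following standard facts about $W$.

> **(C)** A Coxeter element $c$ exists. It is a product of $n$ reflections, $\zeta$ is a simple eigenvalue of $c$, and $1$ is not an eigenvalue.

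These facts follow uniformly from the relation $d_i+d_i^*=h$ between degrees and codegrees [Sp; Be2, §§1, 2, 7]. That well-generated groups satisfy this relation was observed on the classification [OS]. This observation underlies the very definition of $\mathrm{NCP}_W$, and we do not reprove it. Groups that are not well generated are not treated here.

### Method and related work

We rescale each root so that its scalar product with $v_0$ is $1$, and study the convex hull of the roots of the reflections below $c$. The facets of this second polytope correspond to the factorisations of $c$ into two irreducible blocks (Theorem 4.1). Local convexity comes from the fact that no element of $W$ has an eigenvalue on the open arc from $1$ to $\zeta$. Global convexity then follows by a covering argument.

Several ideas have earlier sources.

- The linear algebra of Section 1 is that of Brady and Watt [BW1].
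- Bessis studied the arrangement as seen from $v_0$ in [Be1, §4].
- In type $A$, our root polytope is dual to the cone of expansive motions of a convex polygon [RSS].
- In simply-laced types, Lemma 2.1 reflects the total stability of the Gepner point [Q]. Section 5 imitates Harder–Narasimhan filtrations [Br], although no category is involved.
- Lemma 3.1 is a polyhedral variant of van Heijenoort's theorem [vH].
- For real groups, the description of meets in Theorem B is in [Re1].
- The nerve argument of Section 8 follows the plan of [De] and [Be2], with convex cones replacing the Lyashko–Looijenga covering.

Sections 1 to 5 describe the root polytope. Theorem B is proved in Section 6, Theorem A in Section 7, and Theorem C in Section 8.

## 1. Coxeter elements and the Euler form

The scalar product is linear in the first variable. Put $\theta=\pi/h$, so that $\zeta=e^{2i\theta}$. Put $Z(x)=\langle x,v_0\rangle$, so that $Z(cx)=\zeta Z(x)$.

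**Lemma 1.1.** *No element of $W$ has an eigenvalue $e^{is}$ with $0<s<2\theta$.*

*Proof.* Some fundamental invariant, of degree $d\le h$, is nonzero on the eigenvector. Hence $e^{ids}=1$. ∎

The *root* of a reflecting hyperplane $H$ is the vector $\alpha\perp H$ with $Z(\alpha)=1$. It exists because $v_0$ is regular. We write $e_\alpha$ for the order of the pointwise stabiliser $W_H$. The operator $\tau=\zeta^{-1}c$ permutes the roots, and it permutes the roots of the reflections below $c$.

Define the *Euler form* by $\chi(x,y)=\langle(1-c)^{-1}x,y\rangle$. Since $(1-c)^{-1}+(1-c^{-1})^{-1}=1$, we have
$$\chi(x,y)+\overline{\chi(y,x)}=\langle x,y\rangle,\qquad \zeta\chi(y,x)=-\overline{\chi(\tau x,y)}.\tag{1.1}$$
In particular $\chi$ is nondegenerate on every subspace.

Write $\operatorname{Fix}w=\ker(w-1)$ and $\operatorname{Mov}w=(\operatorname{Fix}w)^\perp$. Let $c=uw$ be reduced. Counting dimensions gives $V=\operatorname{Mov}u\oplus\operatorname{Mov}w$. On $\operatorname{Fix}w$ we have $c=u$, so
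$$(1-c)\operatorname{Fix}w=\operatorname{Mov}u,\qquad \chi(\operatorname{Mov}u,\operatorname{Mov}w)=0.\tag{1.2}$$
Taking for $u$ a reflection with root $\beta$ and nontrivial eigenvalue $\varepsilon$, we also obtain
$$\chi(\beta,\beta)=|\beta|^2/(1-\varepsilon).\tag{1.3}$$

For $w\preccurlyeq c$, let $P_w$ be the projection onto $\operatorname{Mov}w$ along $\{x\mid\chi(x,\operatorname{Mov}w)=0\}$. Let $Q_w$ be the projection onto $\operatorname{Mov}w$ along $\{x\mid\chi(\operatorname{Mov}w,x)=0\}$. Thus $Q_u+P_w=1$ when $c=uw$ is reduced. By (1.2),
$$P_w=(1-w)(1-c)^{-1},\qquad Q_w=(1-w^{-1})(1-c^{-1})^{-1}.$$
Put $T=(1-c)/(1-\zeta)$. Then
$$(1-w)v=(1-\zeta)P_wTv,\qquad (1-w^{-1})v=(\zeta-1)c^{-1}Q_{cwc^{-1}}Tv,\tag{1.4}$$
and therefore
$$\begin{aligned}\operatorname{Re}Z\big((1-w)v\big)&=2\sin\theta\;\operatorname{Im}\big(e^{i\theta}Z(P_wTv)\big),\\ \operatorname{Re}Z\big((1-w^{-1})v\big)&=-2\sin\theta\;\operatorname{Im}\big(e^{-i\theta}Z(Q_{cwc^{-1}}Tv)\big).\end{aligned}\tag{1.5}$$

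**Remark 1.2 (duality).** Replace $V$ by the conjugate space and $c$ by $c^{-1}$. This preserves (C) and the roots. It transposes $\chi$, conjugates $Z$, reverses factorisations, and exchanges $P$ and $Q$.

## 2. A positivity property of the roots

For a root $\alpha$, put $a(\alpha)=\frac12|\alpha|^2\cot(\pi/e_\alpha)\ge0$. Let $\Gamma$ be the closed sector $\{\rho e^{i\varphi}\mid\rho\ge0,\ 0\le\varphi\le\pi-2\theta\}$.

**Lemma 2.1.** *Let $r\preccurlyeq c$ be a reflection with root $\beta$, and let $\alpha$ be any root of $W$.*

1. *The nontrivial eigenvalue of $r$ is $e^{2i\pi/e_\beta}$, and $\operatorname{Im}\chi(\beta,\beta)=a(\beta)$.*
2. *If $\alpha\ne\beta$, each of $\chi(\alpha,\beta)$ and $\chi(\beta,\alpha)$ is zero or has imaginary part $>a(\alpha)$.*
3. *Both $\chi(\alpha,\beta)$ and $\chi(\beta,\alpha)$ lie in $\Gamma$.*

*Proof.* Let $g\in W$ have eigenvalues $e^{i\theta_j}$, with $0\le\theta_j<2\pi$. Let $\alpha_j$ be the coordinates of $\alpha$ in an orthonormal eigenbasis. By Lemma 1.1, the function
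$$m_g(s)=\operatorname{Im}\langle(1-e^{-is}g)^{-1}\alpha,\alpha\rangle=\tfrac12\sum_j|\alpha_j|^2\cot\frac{\theta_j-s}2$$
is continuous on $(0,2\theta)$.

We claim that it never takes the values $\pm a(\alpha)$. Otherwise, put $y=(1-e^{-is}g)^{-1}\alpha$. The real part of $\langle y,\alpha\rangle$ is $|\alpha|^2/2$, so $\langle y,\alpha\rangle=|\alpha|^2/(1-\varepsilon)$ with $\varepsilon=e^{\pm2i\pi/e_\alpha}$. The reflection $t\in W$ with root $\alpha$ and eigenvalue $\varepsilon$ then satisfies $(1-t)y=\alpha$. Hence $t^{-1}gy=e^{is}y$, contradicting Lemma 1.1.

Take $g=c$. Since $Z(\alpha)\neq0$, we have $m_c(s)\to+\infty$ as $s\to2\theta$. So $m_c>a(\alpha)$ throughout the interval, and letting $s\to0$ gives
$$\operatorname{Im}\chi(\alpha,\alpha)\ge a(\alpha).\tag{2.1}$$
For $\alpha=\beta$, comparison with (1.3) proves (1).

For (2), suppose $\alpha\neq\beta$ and $\chi(\alpha,\beta)\ne0$, and take $g=u=cr^{-1}$. By (1.2), $\alpha\notin\operatorname{Mov}u$, so $m_u(s)\to-\infty$ as $s\to0$. Hence $m_u<-a(\alpha)$ throughout the interval. We compute its limit at $2\theta$.

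The vector $\gamma=\alpha-\beta$ is nonzero and orthogonal to $v_0$. Since $\zeta$ is a simple eigenvalue, we can solve $(1-\bar\zeta c)y'=\gamma$. After adding a multiple of $v_0$ to $y'$, we may assume $(1-r)y'=-\beta$. Then $\langle y',\beta\rangle=-\chi(\beta,\beta)$ by (1.3). The vector $y=ry'=y'+\beta$ satisfies $(1-\bar\zeta u)y=\alpha$. So the limit is $\operatorname{Im}\langle y,\alpha\rangle$, and this number is at most $-a(\alpha)$.

The eigenvalues of $c$ on $v_0^\perp$ have arguments in $(2\theta,2\pi)$, and $\cot$ is decreasing. Therefore
$$\delta:=\operatorname{Im}\langle y',\gamma\rangle-\operatorname{Im}\chi(\gamma,\gamma)>0.$$
Expand $\langle y,\alpha\rangle=\langle y',\gamma\rangle+\langle y',\beta\rangle+\langle\beta,\alpha\rangle$ using (1.1). This gives
$$\operatorname{Im}\langle y,\alpha\rangle=\delta+\operatorname{Im}\chi(\alpha,\alpha)-2\operatorname{Im}\chi(\alpha,\beta).$$
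With (2.1), we get $\operatorname{Im}\chi(\alpha,\beta)>a(\alpha)$. The statement for $\chi(\beta,\alpha)$ follows by duality.

For (3), let $z$ be either of the two numbers. We have shown that $\operatorname{Im}z\ge0$. The second identity in (1.1) then gives $\operatorname{Im}(\zeta z)\ge0$. ∎

If both $\alpha$ and $\beta$ are roots of reflections below $c$, we can exchange their roles in (2). The bound then becomes $\max(a(\alpha),a(\beta))$.

**Lemma 2.2.** *Let $ur\preccurlyeq c$ be reduced, where $r$ is a reflection with root $\beta$. Let $\beta'$ be the root of $uru^{-1}$. Then $\beta'\equiv\kappa\beta$ modulo $\operatorname{Mov}u$, where $\kappa=1$ if $\beta\perp\operatorname{Mov}u$, and $0<\arg\kappa\le\pi-2\theta$ otherwise.*

*Proof.* Write $\beta'=\kappa u\beta$. This gives the congruence, and also $a(\beta')=|\kappa|^2a(\beta)$ and $\chi(\beta',\beta)=\kappa\chi(\beta,\beta)$. Since $\beta\notin\operatorname{Mov}u$, we have $\beta'=\beta$ only if $u\beta=\beta$. Otherwise Lemma 2.1 gives
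$$\operatorname{Im}\chi(\beta',\beta)>\max(a(\beta),a(\beta'))\ge|\kappa|\,a(\beta).$$
With $\psi=\arg\chi(\beta,\beta)\in[0,\pi/2)$, this reads $\sin(\arg\kappa+\psi)>\sin\psi$. As $\chi(\beta',\beta)\in\Gamma$, we get $\psi<\arg\kappa+\psi\le\pi-2\theta$. ∎

## 3. From local to global convexity

Let $A$ be a real affine space of dimension $d\ge2$. Consider a finite nonempty family of convex polytopes of dimension $d-1$ in $A$, called *tiles*. Each tile $F$ comes with an affine function $\lambda_F$ vanishing on it.

Suppose that the facets of the tiles, called *ridges*, are matched in pairs. Two matched ridges are equal as sets and belong to different tiles. The *star* of a face $\sigma$ of a tile is the set of tiles that can be reached from this tile by crossing ridges containing $\sigma$.

**Lemma 3.1.** *Assume the following.*

- (a) *If $F$ and $F'$ are matched along $G$, then $\lambda_F>0$ on $F'\setminus G$.*
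- (b) *Any two tiles are connected by crossing ridges.*
- (c) *For each nonempty face $\sigma$, some affine function vanishes on $\sigma$ and is positive on $F\setminus\sigma$ for all $F$ in its star.*
- (d) *The star of a face of dimension $d-3$ has at most four tiles. (For $d=2$ this is the empty face.)*

*Then the tiles are the facets, each taken once, of a convex polytope on which all the $\lambda_F$ are nonnegative.*

*Proof.* For $d=2$ we have a closed polygon with three or four sides. By (a), each $\lambda_F$ is positive at all vertices outside $F$, as required.

Let $d\ge3$, and argue by induction. Call *corner* a vertex $v$ of a tile together with its star. Slice this star by a small positive level of the function in (c). The slices satisfy the hypotheses in dimension $d-1$. So the tangent cones at $v$ of the tiles in the star are the facets of a pointed convex cone. Its dual cone $N$, in the space $A^*$ of linear forms, is generated by the linear parts of the corresponding $\lambda_F$.

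A facet of $N$ corresponds to an edge $[v,v']$, and is generated by the forms attached to the star of that edge. It is therefore also a facet of the dual cone of a corner at $v'$. The two cones lie on opposite sides of it. Glue all the cones $N$ along these facets.

A face of codimension $2$ of $N$ corresponds to a two-dimensional face of a tile. Transversally to it, the cones glued around it form the normal fan of this convex polygon. So they cover a neighbourhood exactly once.

Remove from $A^*$ the linear spans of all faces of codimension at least $3$. What remains is simply connected. Over it, the glued space is a covering, and this covering is connected by (b). Hence a generic linear form belongs to exactly one cone $N$.

Let $R$ be the convex hull of the tiles. A generic form attains its minimum on $R$ at a vertex, and it belongs to the dual cone of every corner at that vertex. It follows that each $N$ is the full normal cone of $R$ at its vertex, and that there is only one corner at each vertex. Thus $\lambda_F\ge0$ on $R$, and every facet of $R$ contains a tile. A tile and the facet containing it have the same tangent cone at each vertex of the tile, so they coincide. ∎

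## 4. The cone spanned by the roots of a block

### 4.1. Blocks and splittings

Let $\operatorname{Red}(c)$ be the set of factorisations of $c$ into $n$ reflections. A *Hurwitz move* replaces consecutive letters $(r,t)$ by $(t,t^{-1}rt)$, or conversely. By Lemma 2.1(1), we may record each letter by its root. These roots are linearly independent, and they are *triangular*: $\chi(\beta_i,\beta_j)=0$ for $i<j$.

Transitivity of the Hurwitz action is known for non-real groups through the classification [Be2, §7], so we do not assume it. We call *block* the Hurwitz orbit $S$ of a consecutive subword of an element of $\operatorname{Red}(c)$. Its *rank* is the length of its words. We write $\operatorname{Mov}S$, $P_S$ and $Q_S$ for the objects attached to their common product. Let $\Phi(S)$ be the set of roots occurring in $S$, and put
$$C(S)=\sum_{\alpha\in\Phi(S)}\mathbb R_{\ge0}\,\alpha .$$

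Cutting a word of $S$ into consecutive pieces, possibly empty, gives a *splitting* $(S_1|\cdots|S_m)$ into blocks. Hurwitz moves can bring any piece, unchanged, to the front or to the back. If the same pieces form splittings in two different orders, the inverted pairs are orthogonal by (1.1). The two orders then differ by exchanges of orthogonal neighbours.

A nonempty block is *irreducible* if it has no splitting into two nonempty orthogonal pieces. Every block splits into mutually orthogonal irreducible components, and $\Phi(S)$ is the union of their root sets.

For a splitting $(U|U')$ of $S$, define two real linear forms on $\operatorname{Mov}S$:
$$\lambda_{U|U'}(x)=\operatorname{Im}Z(P_{U'}x),\qquad f_U(x)=\sum_{\beta\in\Phi(U')}\operatorname{Im}\big(e^{i\theta}\chi(x,\beta)\big).$$
By Lemma 2.1(3), $f_U$ is nonnegative on $\Phi(S)$, and it vanishes there exactly on the roots lying in $\operatorname{Mov}U$. Taking $U$ of rank one, we see that every element of $\Phi(S)$ spans an extreme ray of $C(S)$.

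### 4.2. The facets

**Theorem 4.1.** *Let $S$ be a block of rank $k$.*

1. *For every splitting $(U|U')$, the form $\lambda_{U|U'}$ is nonnegative on $\Phi(S)$, and vanishes there exactly on $\Phi(U)\cup\Phi(U')$.*
2. *If $S$ is irreducible and $k\ge2$, then $C(S)$ has real dimension $2k-1$. Its facets are the cones $C(U)+C(U')$, where $(U|U')$ runs over the splittings into two irreducible blocks.*

We first note two consequences. They hold for $S$ as soon as the theorem holds in ranks $\le k$, and they are used in the induction.

**(F1)** *Every face of $C(S)$ equals $C(S_1)+\dots+C(S_m)$ for a splitting $(S_1|\cdots|S_m|S')$ with $S_1,\dots,S_m$ irreducible.*

This follows by iterating (2) and moving the unused pieces to the back.

**(F2)** *If $U$ is a piece of a splitting of $S$, then $\Phi(S)\cap\operatorname{Mov}U=\Phi(U)$. Every triangular sequence in $\Phi(S)$ begins a word of $S$. In particular a block is determined by its roots.*

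For the first statement, move $U$ to the front and apply (1). For the second, choose a splitting $(\beta_1|U')$. The remaining roots of the sequence lie in $\Phi(U')$, and we iterate.

The blocks $S_j$ in (F1) are determined by the face. Indeed $\dim C(S_j)=2\operatorname{rk}S_j-1$, so $\Phi(S_j)$ cannot be divided between two complementary proper subspaces of $\operatorname{Mov}S_j$.

*Proof of Theorem 4.1.* We use induction on $k$. The case $k\le1$ is trivial, and a reducible block is treated component by component. So let $S$ be irreducible, with $k\ge2$. We work in the affine space
$$A=\{x\in\operatorname{Mov}S\mid Z(x)=1\},$$
of real dimension $d=2k-2$. The roots of $S$ are the vertices of the polytope $A\cap C(S)$.

*Step 1: rank two.* Let $(\beta_0,\beta_1)$ be a word of $S$. Use on $A$ the complex coordinate $\kappa$ defined by $P_{\beta_1}x=\kappa(x)\beta_1$. Then $\kappa(\beta_0)=0$, $\kappa(\beta_1)=1$ and $\lambda_{\beta_0|\beta_1}=\operatorname{Im}\kappa$.

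By Lemma 2.1, all the other roots lie in the open half-plane
$$\operatorname{Im}\big(\kappa\,\chi(\beta_1,\beta_1)\big)>\operatorname{Im}\chi(\beta_1,\beta_1).$$
Its intersection with the real axis is contained in $(1,\infty)$. The root $\beta'$ such that $(\beta',\beta_0)\in S$ has $\operatorname{Im}\kappa>0$, by Lemma 2.2. If a root $\alpha\neq\beta_0,\beta_1$ had $\operatorname{Im}\kappa\le0$, the segment $[\alpha,\beta']$ would meet $(1,\infty)$. Then $\beta_1$ would not be a vertex.

So every word gives an edge of the polygon. Each root is the first letter of one word and the second letter of another, so these are all the edges.

*Step 2: the tiles.* Let $k\ge3$. To each splitting $(U|U')$ into two irreducible blocks we attach the tile $A\cap(C(U)+C(U'))$ and the function $\lambda_{U|U'}$. By induction the tile has dimension $d-1$.

Let $\mathbf S=(S_1|\cdots|S_m)$ be a splitting into $m\geq 2$ irreducible blocks. Order the pieces by the transitive closure of the relation "$i<j$ and $S_i\not\perp S_j$". This poset is connected. The tiles obtained by merging pieces of $\mathbf S$ correspond to its connected order ideals with connected complement. We say that these tiles *coarsen* $\mathbf S$.

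Consider the cone of order-preserving functions on this poset, modulo constants. It is pointed, of dimension $m-1$. Its faces correspond to the partitions of the poset into connected parts that are compatible with the order [St, §1]. So its extreme rays are the tiles coarsening $\mathbf S$, its two-dimensional faces are the coarsenings into three irreducible blocks, and its facets are the cover relations. Consequently:

- for $m=3$, exactly two tiles coarsen $\mathbf S$;
- for $m=4$, at most four tiles do, since a triangle-free graph on four vertices has at most four edges;
- for any $m$, the tiles coarsening $\mathbf S$ are connected through three-block coarsenings.

By induction, ridges are of two kinds. The first kind is given by a splitting into three irreducible blocks, and we match the two tiles that coarsen it. The second kind is $A\cap C(U)$ with $U$ of rank $k-1$, and we match the tiles $(U|\beta)$ and $(\beta'|U)$.

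*Step 3: the hypotheses of Lemma 3.1.*

(a) Take two tiles matched along a ridge of the first kind. On each piece of one tile, the function of the other tile is the form $\lambda$ of a splitting of that piece, possibly a trivial one. So the inductive statement (1) gives (a). For a ridge of the second kind, Lemma 2.2 gives
$$\lambda_{U|\beta}(\beta')=\operatorname{Im}\kappa>0,\qquad\lambda_{\beta'|U}(\beta)=-\operatorname{Im}\kappa^{-1}>0.$$

(b) Every tile coarsens a word of $S$, and the tiles coarsening a given word are connected. A Hurwitz move either exchanges two orthogonal letters, or preserves the splitting in which these two letters are merged. In both cases the two words have a common coarsening tile.

(c) Let $\sigma$ be a nonempty face of a tile. By (F1) for the two pieces, it is given by a splitting $(S_1|\cdots|S_m|S')$ of $S$. Let $S_*$ be the concatenation of $S_1,\dots,S_m$. For $x=\sum x_j$ with $x_j\in\operatorname{Mov}S_j$, put
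$$f(x)=\sum_j j\operatorname{Im}Z(x_j),$$
and extend $f$ linearly to $\operatorname{Mov}S$.

Let $(U|U')$ be any tile having $\sigma$ as a face. Each $S_j$ is a piece of a splitting of $U$ or of $U'$. Let $\alpha$ be a root of $U$, say, lying in $\operatorname{Mov}S_*$. By (F2), $\alpha$ belongs to the concatenation of those $S_j$ that lie in $U$. Since $\operatorname{Im}Z(\alpha)=0$, the number $f(\alpha)$ is a positive combination of the values at $\alpha$ of the forms $\lambda$ attached to the cuts of this concatenation. By induction $f(\alpha)\ge0$, with equality only if $\alpha$ lies in some $\Phi(S_j)$. So $f_{S_*}+\epsilon f$ satisfies (c) for small $\epsilon>0$.

(d) The dimension of $\sigma$ is $2\operatorname{rk}S_*-m-1$. If it equals $d-3$, then $(\operatorname{rk}S_*,m)$ is $(k,4)$ or $(k-1,2)$. The first case was settled in Step 2.

In the second case, a tile having $\sigma$ as a face has $S_1$, $S_2$ or $S_*$ as its first or its second piece. This choice determines the tile, since the one missing root is determined by triangularity. There are thus six possibilities. If $S_1\perp S_2$, then $S_*$ is reducible and cannot occur. Otherwise $S_2$ cannot be the first piece and $S_1$ cannot be the second. At most four possibilities remain.

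Lemma 3.1 now proves (2). It also proves (1) when both pieces are irreducible.

*Step 4: other splittings.* Suppose only $U'$ is irreducible. On $A$, the form $\lambda_{U|U'}$ is the sum of the forms attached to the splittings $(U_j|\text{rest})$, where $U_j$ runs over the components of $U$. The second pieces are irreducible because $S$ is. For general $U'$, the form $\lambda_{U|U'}$ is the sum of the forms attached to $(\text{rest}|U'_j)$, where $U'_j$ runs over the components of $U'$.

This proves nonnegativity. A root at which $\lambda_{U|U'}$ vanishes belongs to a piece of one of these auxiliary splittings. That piece has smaller rank, and induction applied to it shows that the root lies in $\Phi(U)\cup\Phi(U')$. ∎

**Remark 4.2.** For $G(3,3,3)$, the polytope $A\cap C(S)$ with $S=\operatorname{Red}(c)$ has dimension $4$, with $8$ vertices and $16$ tetrahedral facets. For $G_{24}$ it has $14$ vertices, and its facets are $14$ tetrahedra and $14$ pyramids over quadrilaterals.

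## 5. Decomposition by phases

**Lemma 5.1.** *Let $(U|U')$ be a splitting of $S$, and $\alpha\in\Phi(S)$. Then $Z(P_{U'}\alpha)$ and $\overline{Z(Q_U\alpha)}$ lie in $\Gamma$. Each of them vanishes only if the corresponding projection of $\alpha$ vanishes.*

*Proof.* By duality it suffices to treat $P_{U'}$. The inequality $\operatorname{Im}Z(P_{U'}\alpha)\ge0$ and the last assertion follow from Theorem 4.1(1).

It remains to show that $\operatorname{Im}(\zeta Z(P_{U'}x))\ge0$ on $C(S)$. This form vanishes on $C(U)=C(S)\cap\operatorname{Mov}U$, which is a face. So it suffices to check the inequality on the faces that cover $C(U)$.

In the description (F1) of such a face, $C(U)$ is obtained by replacing one $C(S_j)$ by a facet. This must lower the complex span, so $S_j$ is a single root $\beta$. Move $\beta$ to the right past the following pieces. By Lemma 2.2, it is congruent modulo $\operatorname{Mov}U$ to $\kappa\tilde\beta$, where $\tilde\beta$ is a root in $\operatorname{Mov}U'$ and $\kappa\in\Gamma$. Hence $Z(P_{U'}\beta)=\kappa\in\Gamma$. ∎

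Let $I=[a,b]$, with $0<b-a\le2\theta$. Denote by $C_I(S)$ the convex cone generated by the vectors $e^{i\varphi}\alpha$, for $\varphi\in I$ and $\alpha\in\Phi(S)$. It has nonempty interior in $\operatorname{Mov}S$.

**Proposition 5.2.** *For $x\in\operatorname{Mov}S$, the following are equivalent.*

1. $x\in C_I(S)$.
2. *For every splitting $(U|U')$ of $S$,*
$$\operatorname{Im}\big(e^{-ia}Z(P_{U'}x)\big)\ge0\quad\text{and}\quad\operatorname{Im}\big(e^{-ib}Z(Q_Ux)\big)\le0.$$
3. *There is a splitting $(S_1|\cdots|S_m)$ such that $x=\sum_j e^{i\varphi_j}y_j$, with $y_j\in C(S_j)$ and $b\ge\varphi_1\ge\dots\ge\varphi_m\ge a$.*

*Proof.* Clearly (3) implies (1), and (1) implies (2) by Lemma 5.1.

Assume (2), and suppose first that $b-a<2\theta$. We use induction on the rank. Increase the lower endpoint continuously from $a$, stopping at the last value $a'\le b$ up to which (2) holds.

Suppose $a'=b$. In each irreducible component of $S$, the component of $e^{-ib}x$ has real $Z$ and satisfies the inequalities of Theorem 4.1. In rank at least $2$, it therefore lies in the cone of that component. In rank one it is a real multiple of the root, and the inequality at $a$ shows that this multiple is nonnegative. So (3) holds.

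Suppose $a'<b$. The first inequality is an equality at $a'$ for some nonempty $U'$, which we choose of minimal rank. Then $U'$ is irreducible, since the form is additive over components. We claim that $y=e^{-ia'}P_{U'}x$ lies in $C(U')$.

If $\operatorname{rk}U'\ge2$, this follows from Theorem 4.1(2). If $U'$ is a root $\beta$, then $y=t\beta$ with $t$ real. Use the splitting $(\beta'|U)$. By Lemma 2.2, $Q_{\beta'}x=te^{ia'}\kappa^{-1}\beta'$. Since $0<b-a'+\arg\kappa<\pi$, the second inequality forces $t\ge0$.

Finally, $Q_Ux=x-e^{ia'}y$ satisfies (2) for $U$ and $[a',b]$. Induction gives (3).

Now let $b-a=2\theta$. The cone defined by (2) has nonempty interior, and its interior points satisfy (2) for a smaller interval. The set defined by (3) is closed, so it contains the whole cone. ∎

We call the $\varphi_j$ in (3) the *phases* of the decomposition. Lemma 5.1 also gives the following strict version of (2).

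**(S)** *Suppose $x=\sum z_\alpha\alpha$, where the $z_\alpha$ are nonzero and have arguments in $(a,b)$. Then the first inequality in (2) is strict unless $P_{U'}$ kills every $\alpha$ occurring in the sum. The same holds for the second inequality and $Q_U$.*

For any splitting of $S$, this applies to the interior points of $C_I(S_1)$, where $S_1$ is a block with $\Phi(S_1)\subseteq\Phi(S)$. For such points, all the roots of $S_1$ can be made to occur.

## 6. Hurwitz action and the lattice property

The normal cone of $K$ at $v_0$ is the Dirichlet domain
$$\mathcal D=\{v\in V\mid\operatorname{Re}Z((1-g)v)\ge0\ \text{ for all } g\in W\}.$$
Its translates under $W$ cover $V$. Fix a Hurwitz orbit $O\subseteq\operatorname{Red}(c)$.

**Lemma 6.1.** *Let $Tv\in C_I(O)$, where $I$ has length $<2\theta$. There is a splitting $(U|U')$ of $O$ such that the roots of $W$ orthogonal to $v$ are exactly those lying in $\operatorname{Mov}U'$.*

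*Proof.* Write $Tv=\sum_{\alpha\in\Psi}z_\alpha\alpha$, with $z_\alpha\neq0$ of argument in $I$. For any root $\gamma$,
$$\langle v,\gamma\rangle=(1-\zeta)\sum_{\alpha\in\Psi}z_\alpha\chi(\alpha,\gamma).$$
By Lemma 2.1(3), the terms of the sum lie in a sector of angle $<\pi$. So $\gamma\perp v$ if and only if $\chi(\Psi,\gamma)=0$.

Consider the smallest face of $C(O)$ containing $\Psi$. The vector $\sum_{\alpha\in\Psi}\alpha$ is a strictly positive combination of all the roots of this face. By the same sector argument, $\chi(\Psi,\gamma)=0$ if and only if $\chi(\cdot,\gamma)$ vanishes on the face. By (F1), the face spans $\operatorname{Mov}U$ for a splitting $(U|U')$. The condition is then $\gamma\in\operatorname{Mov}U'$. ∎

**Lemma 6.2.** *If $\mathcal D$ contains a nonempty open subset of a flat $L$, then $L^\perp=\operatorname{Mov}U'$ for some splitting $(U|U')$ of $O$.*

*Proof.* Choose $v$ in this open subset and in no smaller flat. Then $e^{i\varphi}v\in\mathcal D$ for all small $\varphi$. By (1.5), $Tv$ satisfies Proposition 5.2(2) for an interval $[-\theta',\theta']$ with $\theta'<\theta$. Now apply Lemma 6.1, noting that $L^\perp$ is spanned by the roots orthogonal to $v$. ∎

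**Proposition 6.3.** *We have $O=\operatorname{Red}(c)$.*

*Proof.* Take flats $L_1\subset\dots\subset L_n=V$ with $\dim L_j=j$. Choose successively points $p_j\in L_j$ with two properties.

- The point $p_j$ lies on no wall of a translate of $\mathcal D$, except those containing $L_j$.
- The point $p_{j+1}$ is so close to $p_j$ that every translate of $\mathcal D$ containing $p_{j+1}$ contains $p_j$.

After applying an element of $W$, we have $p_n\in\mathcal D$. Then $\mathcal D$ contains an open subset of every $L_j$.

By Lemma 6.2, each $L_j^\perp$ is the moved space of a final piece of $O$. By (F2), a word of each of these pieces can be extended on the left to a word of the next larger one. So $O$ contains a word $(\beta_1,\dots,\beta_n)$ in which $\beta_{j+1},\dots,\beta_n$ span $L_j^\perp$ for every $j$. Triangularity determines this word from the flag. The flag does not depend on $O$, so all Hurwitz orbits have a word in common. ∎

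By (F2), the reduced words of each $w\in\mathrm{NCP}_W$ now form a single block. We write $\Phi(w)$, $C(w)$ and $C_I(w)$ accordingly. Moreover $u\preccurlyeq w$ if and only if $\operatorname{Mov}u\subseteq\operatorname{Mov}w$.

*Proof of Theorem B.* Let $u,w\in\mathrm{NCP}_W$. Define $v$ by
$$Tv=\sum_{\alpha\in\Phi(cu^{-1})}\alpha+\sum_{\alpha\in\Phi(cw^{-1})}\alpha .$$
By Lemma 2.1(3) and (1.2), a root of $W$ is orthogonal to $v$ exactly when it lies in $\operatorname{Mov}u\cap\operatorname{Mov}w$. By Lemma 6.1, these are the roots lying in $\operatorname{Mov}z$ for some $z\in\mathrm{NCP}_W$.

The moved space of any element of $\mathrm{NCP}_W$ is spanned by roots. Hence $z$ is the greatest lower bound of $u$ and $w$. A finite poset with meets and a maximum is a lattice.

The parabolic subgroups $W_z$ and $W_u\cap W_w$ contain the same reflections. They are therefore equal, by Steinberg's theorem. ∎

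## 7. The Dirichlet domain and the faces of $K$

### 7.1. Moving the interval of phases

Let $J$ be an open interval of length at most $2\theta$, and $u\in\mathrm{NCP}_W$. Let $D_J(u)$ be the preimage under $T$ of the interior of $C_{\bar J}(u)$ in $\operatorname{Mov}u$. By (1.2), it is a nonempty open convex subset of $\operatorname{Fix}(u^{-1}c)$. Put
$$\Omega_s=D_{(s,s+2\theta)}(c).$$
By (1.5) and Proposition 5.2,
$$\overline{\Omega}_{-\theta}=\{v\mid\operatorname{Re}Z((1-w^{\pm1})v)\ge0\ \text{ for all } w\in\mathrm{NCP}_W\}\supseteq\mathcal D.\tag{7.1}$$
For each root $\gamma$, the form $\langle\cdot,\gamma\rangle$ maps $\overline\Omega_s$ into a closed half-plane, by Lemma 2.1(3). Hence $\Omega_s\subseteq V^{\rm reg}$.

Let $v\in\overline\Omega_s$ be regular, and decompose $Tv$ as in Proposition 5.2(3), with nonempty pieces. Each $y_j$ is a positive combination of roots that span $\operatorname{Mov}S_j$. Otherwise (F1) would give $Tv\in\operatorname{Mov}u$ for some $u\prec c$, and $v$ would not be regular. It follows that $v\in\Omega_s$ exactly when all the phases lie in $(s,s+2\theta)$. Indeed, a phase at an endpoint turns one of the inequalities of Proposition 5.2(2) into an equality.

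For $s<s'<s+2\theta$ and $c=uw$ reduced, put
$$\Omega_{s,s'}(w)=D_{(s',s+2\theta)}(u)+D_{(s,s')}(w).$$
This is an open subset of $\Omega_s$.

**Lemma 7.1.** *For fixed $s$ and $s'$, the sets $\Omega_{s,s'}(w)$ are pairwise disjoint. The element $w$ maps $\Omega_{s,s'}(w)$ onto $\Omega_{s',s+2\theta}(u)$.*

*Proof.* Let $v\in\Omega_{s,s'}(w)$, and write $Tv=x_u+x_w$ accordingly. For any reduced product $c=u'w'$,
$$\operatorname{Im}e^{-is'}Z(P_{w'}Tv)=\operatorname{Im}e^{-is'}Z(x_w)+\operatorname{Im}e^{-is'}Z(P_{w'}x_u)-\operatorname{Im}e^{-is'}Z(Q_{u'}x_w).$$
The last two terms contribute nonnegatively. By (S), they both vanish only if $u\preccurlyeq u'$ and $w\preccurlyeq w'$, that is, if $w'=w$. So $w$ is the unique minimiser of the left-hand side, which proves disjointness.

The element $w$ is the identity on $\operatorname{Fix}(u^{-1}c)$. On $\operatorname{Fix}(w^{-1}c)$ it agrees with $c=\zeta\tau$. So it maps $D_{(s,s')}(w)$ onto $D_{(s+2\theta,s'+2\theta)}(cwc^{-1})$. Since $c=(cwc^{-1})u$, the second assertion follows. ∎

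Call $s\in\mathbb R$ a *cut* of a regular orbit $Wv$ if this orbit misses $\partial\Omega_s$. This is an open condition on $(s,v)$. If $s$ is not a cut, then $s$ or $s+2\theta$ is an argument of one of the finitely many nonzero numbers $Z(P_wTgv)$, $Z(Q_wTgv)$. So all real numbers outside a discrete set are cuts.

Let $s<s'<s+2\theta$ be cuts, and $v\in\Omega_s$. Let $w$ be the product of the pieces of $Tv$ of phase $<s'$. No phase equals $s'$, for otherwise $wv$ would lie in $\partial\Omega_{s'}$. Hence $v\in\Omega_{s,s'}(w)$.

We thus obtain a *transition* $v\mapsto wv$ from the points of the orbit in $\Omega_s$ to those in $\Omega_{s'}$. It has the following properties.

- It is bijective, by Lemma 7.1 applied also to $(s',s+2\theta)$. Note that $s+2\theta$ is a cut, since $\Omega_{s+2\theta}=c\,\Omega_s$.
- The element $w$ is locally constant in $v$.
- For cuts $s<s'<s''<s+2\theta$, grouping the pieces by phase gives the reduced product
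$$w_{s,s''}=w_{s',s''}\,w_{s,s'}.\tag{7.2}$$

### 7.2. The fundamental domain

**Proposition 7.2.** *Each $W$-orbit meets $\Omega_s$ at most once, and $\mathcal D=\overline\Omega_{-\theta}$.*

*Proof.* The transitions identify the finite sets $Wv\cap\Omega_s$, for the various cuts $s$. They are the fibres of a finite covering $Y\to W\backslash V^{\rm reg}$.

Each $\Omega_s$ maps continuously to $Y$: send $v$ to itself, viewed in $\Omega_{s'}$ for a cut $s'$ close to $s$. The images are connected, they cover $Y$, and they overlap for nearby values of $s$. So $Y$ is connected.

The space $W\backslash V\simeq\mathbb C^n$ is simply connected. Hence $\pi_1(W\backslash V^{\rm reg})$ is generated by conjugates of small meridians around generic points of the discriminant. We show that these meridians act trivially on the fibre of $Y$.

Let $p$ lie on exactly one reflecting hyperplane $H$. Choose $s$ so that neither $s$ nor $s+2\theta$ is an argument of a nonzero number $Z(P_wTgp)$ or $Z(Q_wTgp)$. Consider orbits near $Wp$, and cuts near $s$. Every point of the fibre is then near a translate of $p$ lying in $\overline\Omega_s$. We may suppose that this translate is $p$ itself.

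By the choice of $s$, the nonzero terms in the decomposition of $Tp$ have phases in $(s,s+2\theta)$. This has two consequences.

First, by Lemma 6.1, $H$ is the hyperplane of a reflection $r\preccurlyeq c$. By Lemma 2.1(1), the two strict inequalities of (7.1) attached to $r^{\pm1}$ define an open fundamental sector for $W_H=\langle r\rangle$. Each $\Omega_{s'}$ lies in a scalar rotation of this sector. So at most one point of the fibre is near $p$.

Second, suppose $v\in\Omega_{s',s''}(w)$ with $w\ne1$. Then $Z(P_wTv)$ has argument in $(s',s'')$. When $v$ is close enough to $p$, and $s',s''$ are close enough to $s$, this forces $Z(P_wTp)=0$. By (S) and (1.4), $w$ fixes $p$.

So the transitions keep the point of the fibre near $p$, and a small meridian brings it back to itself. The covering $Y$ therefore has one sheet.

The orbits for which $s$ is a cut are dense. Hence the open set $\Omega_s\cap g\Omega_s$ is empty for $g\neq1$. Finally, let $v\in\Omega_{-\theta}$, and choose $g$ with $gv\in\mathcal D$. By (7.1), $g\Omega_{-\theta}$ meets $\overline\Omega_{-\theta}$. So $g=1$ and $v\in\mathcal D$. ∎

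### 7.3. Proof of Theorem A

(1) Suppose $Pv_0$ is the vertex set of a face of $K$, and let $L$ be the flat fixed by $P$. The vectors $v$ such that $\operatorname{Re}\langle v,\cdot\rangle$ attains its maximum on $K$ exactly along this face form a $P$-invariant convex subset of $\mathcal D$. By averaging, this set meets $L$. All points of $Pv_0$ have the same projection to $L$, so the intersection is open in $L$. By Lemma 6.2, $P$ is noncrossing.

Conversely, let $P=W_u$ and $L=\operatorname{Fix}u$. Take $v$ in $D_{(-\theta,\theta)}(cu^{-1})$, which is open in $L$ and contained in $\mathcal D$. By (S), (1.4) and (1.5), an inequality of (7.1) is an equality at $v$ only if $w$ fixes $L$, that is, if $w\in P$.

So, near $v$, the cone $\mathcal D$ contains the Dirichlet domain of $P$. Hence $P\mathcal D$ is a neighbourhood of $v$, and $v\in g\mathcal D$ exactly when $g\in P$. This says that the face of $K$ maximising $\operatorname{Re}\langle v,\cdot\rangle$ has vertex set $Pv_0$.

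(2) The outer normals of the facets of $K$ through $v_0$ are the extreme rays of $\mathcal D=T^{-1}C_{[-\theta,\theta]}(c)$. The cones $e^{\pm i\theta}C(c)$ are faces of $C_{[-\theta,\theta]}(c)$, and together they generate it. So these rays are spanned by the vectors $e^{\pm i\theta}\omega$, where $\omega=T^{-1}\beta$ and $\beta\in\Phi(c)$.

If $\beta$ is the root of $r$, then $\mathbb C\omega=\operatorname{Fix}(r^{-1}c)$ is a one-dimensional flat. By Lemma 6.2, every one-dimensional flat is a translate of one of these.

We have $Z(\omega)=1$, $\zeta K=K$, and $e^{i\varphi}\omega\in\mathcal D$ for $|\varphi|\le\theta$. So the projection of $K$ onto $\mathbb C\omega$ is the regular $h$-gon having the projection of $v_0$ as a vertex. Its edges have normals $\zeta^je^{i\theta}\omega$. These vectors and their translates are exactly the facet normals of $K$. ∎

## 8. The braid group

By Theorem B and Michel's criterion for interval monoids [Be1, §0.5], $\mathbf B$ is a Garside group whose simple elements are the $[w]$. Let $\mathcal G$ be the simplicial complex with vertex set $\mathbf B$ and with simplices $\{g_0,\dots,g_k\}$, where
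$$g_j=[w_j]\,g_{j-1},\qquad w_j\ne1,\qquad w_k\cdots w_1\preccurlyeq c\ \text{ reduced}.$$
This is the flag complex on the Cayley graph of a Garside group with respect to its simple elements. It is contractible [CMW, Theorem 3.1].

*Proof of Theorem C.* By Proposition 7.2, the cuts of a regular orbit are the numbers $s$ such that the orbit meets $\Omega_s$. It then does so in a single point $v_s$.

Let $X$ be the set of regular orbits equipped with a family $(g_s)$ of elements of $\mathbf B$, indexed by the cuts, such that
$$g_{s'}=[w]\,g_s\qquad\text{whenever } s<s'<s+2\theta\ \text{ and }\ v_s\in\Omega_{s,s'}(w).$$
By (7.2), one $g_s$ can be chosen freely, and it determines the others. The transitions are locally constant, so $X$ is a principal $\mathbf B$-covering of $W\backslash V^{\rm reg}$. It suffices to prove that $X$ is contractible.

For $g\in\mathbf B$, let $X_g$ be the open set of points such that $g_s=g$ for some cut $s\in(0,2\theta)$. These sets cover $X$. At a given point of $X$, the values $g_s$ for $s\in(0,2\theta)$ form a simplex of $\mathcal G$.

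Each value is taken on an open interval. Indeed, if $g_s=g_{s'}$, the transition is trivial. The point $v_s=v_{s'}$ then lies in $\Omega_{s''}$ for every $s''$ between $s$ and $s'$.

Fix a simplex $\{g_0,\dots,g_k\}$, and write $c=uw_k\cdots w_1$. Let $E$ be the space of points of $X$ together with cuts $0<s_0<\dots<s_k<2\theta$ such that $g_{s_j}=g_j$. Recording $v=v_{s_0}$ identifies $E$ with the set of tuples $(s_0,\dots,s_k,v)$ such that
$$v\in D_{(s_k,s_0+2\theta)}(u)+\sum_{j=1}^kD_{(s_{j-1},s_j)}(w_j).$$

We use the following elementary fact. An open subset of $M\times\mathbb R^m$ with nonempty convex fibres over a manifold $M$ is homotopy equivalent to $M$. (A partition of unity provides a section, onto which the fibres contract linearly.)

Applied to the projection onto the open simplex of tuples $(s_j)$, it shows that $E$ is contractible. Applied to the projection onto $\bigcap_jX_{g_j}$, whose fibres are products of intervals, it shows that this intersection is nonempty and contractible.

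The cover $(X_g)$ therefore has nerve $\mathcal G$, and its nonempty finite intersections are contractible. By the nerve theorem, $X$ is homotopy equivalent to $\mathcal G$, and so it is contractible. ∎
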